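\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{paragr}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\To}{\longrightarrow}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\KH}{\mathit{KH}}
\newcommand{\KGL}{\mathit{KGL}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\dSch}{\mathit{dSch}}
\newcommand{\Sm}{\mathit{Sm}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}

\title[Homotopy invariance up to Frobenius]{Descent by blow-ups\\
and homotopy invariance up to Frobenius}
\author{Claude}
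\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a scheme of finite type over a field of characteristic $p>0$.
We show that a fixed power of Frobenius, acting on any localizing invariant
of $S$, factors through an object built from finitely many regular varieties.
In particular, on smooth $S$-schemes, the map from $K$-theory to homotopy
invariant $K$-theory has an inverse up to a power of Frobenius. The proof
does not use resolution of singularities. It rests on a general criterion:
every nil-invariant theory with excision for derived blow-ups has descent
for all abstract blow-ups.
\end{abstract}

\maketitle

\section*{Introduction}

Homotopy invariant $K$-theory $\KH$ satisfies descent by blow-ups. This is due
to C.~Haesemeyer \cite{Hae} in characteristic zero, and in general to
D.-C.~Cisinski \cite{Cis}, who deduced it from the representability of $\KH$ by
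the motivic spectrum $\KGL$. M.~Kerz, F.~Strunk and G.~Tamme \cite{KST}
introduced derived blow-ups into the subject and proved a pro-version for
$K$-theory. M.~Land and G.~Tamme \cite{LT} proved descent for all truncating
invariants, and A.~Khan \cite{Khan} reduced the question, for any localizing
invariant, to descent for closed coverings. Two obstacles remain when one wants
to pass from regular to singular varieties in characteristic $p>0$. Most
invariants, beginning with $K$-theory, do not have descent by blow-ups. And for
those which do, the reduction still calls for a local form of resolution of
singularities, such as the one assumed in the last theorem of \cite{Cis} (for
recent work on resolution in large characteristic, see \cite{PS}).

The purpose of this paper is to show that one fixed power of Frobenius removes
both obstacles, in every dimension and for every $p$. For each scheme $S$ of
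finite type over a field of characteristic $p$, there is an integer $N$ such
that, for every localizing invariant $E$, the $N$-th power of Frobenius on $E(S)$
factors through a finite extension of shifts of objects $E(Y)$ with $Y$ regular
(Theorems \ref{main} and \ref{motives}). No continuity, connectivity or homotopy
invariance is asked of $E$, and $p$ is not inverted. It follows that the morphism
$K\to\KH$ of presheaves of spectra on smooth $S$-schemes is invertible up to a
power of Frobenius (Theorem \ref{KKH}).

The closest earlier results concern the limit over all powers of Frobenius.
B.~Bhatt and P.~Scholze \cite{BS} proved descent by blow-ups for perfect complexes
on perfect schemes, and the $K$-theory of perfect rings is homotopy invariant; see
B.~Antieau, A.~Mathew and M.~Morrow \cite{AMM}. The latter result says that each
element of a group $NK_n$ is killed by some power of Frobenius. It gives no common
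bound, since these groups are not finitely generated unless they vanish.
Our statement can also be seen as an analogue, for arbitrary singularities, of
J.~Gubeladze's nilpotence theorem for dilations of toric varieties \cite{Gub,CHWW}.

The new point in the argument is that descent for closed coverings, which is a
hypothesis in \cite{Khan}, follows from nil-invariance and derived blow-ups
(Lemma \ref{two}). The resulting criterion (Theorem \ref{crit}) involves only
commutative rings. It therefore applies to theories obtained by inverting
Frobenius, for which the noncommutative methods of \cite{LT} are not available.
We conclude with M.~Temkin's inseparable local uniformization \cite{Tem}, after a
reduction to valuation rings in the manner of S.~Kelly and M.~Morrow \cite{KM}.

We end with some applications. Above the dimension, $\KH_n$ is the image of a
fixed power of Frobenius on $K_n$. The syntomic cohomology groups $H^i(-,\ZZ_p(j))$
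with $i<j$ are killed by $p^{Nj}$. Bass' conjecture for smooth varieties over a
finite field implies the finite generation of the image of a power of Frobenius on
the $K$-groups of any variety. These results stop short of what resolution of
singularities would give: the regular varieties which occur are not proper, and we
prove no finiteness for the part of $K$-theory killed by Frobenius. The integer
$N$ is not effective.

All schemes are noetherian. Derived schemes are those built from animated (that is,
simplicial) commutative rings, and stable categories are stable $\infty$-categories.

\section{Nil-invariant theories}

\begin{paragr}\label{deftheory}
A derived scheme $Y$ is \emph{bounded} if its underlying scheme is noetherian and
the sheaves $\pi_i\mathcal{O}_Y$ are coherent, and zero for $i\gg0$. Given a scheme
$S$, we write $\dSch_S$ for the category of bounded derived $S$-schemes whose
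underlying scheme is of finite type over $S$.

Let $Y$ be an ordinary affine scheme, and let $f_1,\dots,f_r$ be functions on $Y$,
with $r\geq 1$. The associated \emph{elementary square} is the derived base change,
along $(f_1,\dots,f_r):Y\to\Aff^r_\ZZ$, of the square
\begin{equation}\label{univ}
\vcenter{\xymatrix{
\PP^{r-1}_\ZZ\ar[r]\ar[d]&\Bl_0\Aff^r_\ZZ\ar[d]\\
\{0\}\ar[r]&\Aff^r_\ZZ\, .}}
\end{equation}
Its terms are bounded, since those of \eqref{univ} have finite Tor-dimension over
$\Aff^r_\ZZ$.

A \emph{theory} over $S$ is a presheaf $E$ on $\dSch_S$, with values in a stable
category, such that:
\begin{itemize}
\item[(a)] $E(\varnothing)=0$, and $E$ sends the square associated with a covering by
two open subschemes to a cartesian square;
\item[(b)] $E$ sends elementary squares to cartesian squares.
\end{itemize}
By (a), the object $E(Y)$ is obtained by finite limits from the values of $E$ on
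arbitrarily small affine open subschemes of $Y$. This is what we mean when we say
below that a question is local.

A theory is \emph{nil-invariant} if $E(Y)\to E(Y_\red)$ is invertible for every $Y$ in
$\dSch_S$, where $Y_\red$ is the reduction of the underlying scheme.
\end{paragr}

\begin{paragr}
Until Theorem \ref{crit}, we fix a nil-invariant theory $E$ over $S$, and all schemes
are of finite type over $S$. Closed subsets are given their reduced structure. If $Z$
is closed in $Y$, we write $E(Y,Z)$ for the fibre of $E(Y)\to E(Z)$.

With the notation of \ref{deftheory}, put $Z=V(f_1,\dots,f_r)$ and
$P=Z\times\PP^{r-1}$, and let $B\subset Y\times\PP^{r-1}$ be the closed subset defined
by the equations $f_iT_j=f_jT_i$. Condition (b) and nil-invariance say that the
projection induces an isomorphism
\begin{equation}\label{elem}
E(Y,Z)\overset{\sim}{\To}E(B,P)\, .
\end{equation}

We call a pair of closed subsets $(Y_1,Y_2)$ of a scheme \emph{excisive} if $E$ sends
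the square formed by $Y_1\cap Y_2$, $Y_1$, $Y_2$ and $Y_1\cup Y_2$ to a cartesian
square. This condition is symmetric. It means that the map
$E(Y_1\cup Y_2,Y_1)\to E(Y_2,Y_1\cap Y_2)$ is invertible.
\end{paragr}

\begin{lemma}\label{two}
For any functions $f$ and $g$ on an affine scheme $Y$, the pair $(V(f),V(g))$ is
excisive.
\end{lemma}

\begin{proof}
Put $Y_1=V(f)$, $Y_2=V(g)$ and $Z=Y_1\cap Y_2$. We may assume that $Y=Y_1\cup Y_2$, and
we have to show that the restriction map
$$\rho:E(Y,Z)\To E(Y_1,Z)\oplus E(Y_2,Z)$$
is invertible. Consider the subsets $B$ and $P=Z\times\PP^1$ of $Y\times\PP^1$ attached
to $(f,g)$. Writing $0=[0:1]$ and $\infty=[1:0]$, we have $B=B_1\cup B_2$ and
$P=B_1\cap B_2$, where
$$B_1=(Y_1\times\{0\})\cup P\qquad\text{and}\qquad B_2=(Y_2\times\{\infty\})\cup P\, .$$
Over $\PP^1-\{\infty\}$, we have $B=B_1$ and $B_2=P$. Over $\PP^1-\{0\}$, we have
$B=B_2$ and $B_1=P$. Hence $(B_1,B_2)$ is excisive over each of these two open sets and
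over their intersection, and so it is excisive by (a). Together with \eqref{elem}, this
shows that the projections to $Y$ induce an isomorphism
$$u:E(Y,Z)\overset{\sim}{\To}E(B_1,P)\oplus E(B_2,P)\, .$$
Now the projection $(B_i,P)\to(Y,Z)$ factors through $(Y_i,Z)$. Therefore $u=w\rho$,
where
$$w:E(Y_1,Z)\oplus E(Y_2,Z)\To E(B_1,P)\oplus E(B_2,P)$$
is induced by the maps $(B_i,P)\to(Y_i,Z)$. Thus $w$ has a right inverse. These two maps
of pairs have sections, given by $0$ and by $\infty$, so $w$ also has a left inverse.
It follows that $w$ is invertible, and hence so is $\rho$.
\end{proof}

\begin{prop}\label{closed}
Every pair of closed subsets of a scheme $Y$ is excisive.
\end{prop}

\begin{proof}
The question is local, so let $Y$ be affine. Say that $(Z,W)$ is \emph{universally
excisive} if $(Z\cap C,W\cap C)$ is excisive for every closed subset $C$ of $Y$. We claim
that if $(Z,V(g))$ is universally excisive for every function $g$, then $(Z,W)$ is
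universally excisive for every closed subset $W$.

Write $W=V(g_1,\dots,g_s)$. Given $C$, put $C_0=C\cap(Z\cup W)$ and
$C_j=C_{j-1}\cap V(g_j)$, so that $C_s=C\cap W$. Since $C_j$ contains $C\cap W$, we have
$C_{j-1}=(Z\cap C_{j-1})\cup C_j$. By hypothesis, the maps
$$E(C_{j-1},Z\cap C_{j-1})\To E(C_j,Z\cap C_j)$$
are therefore invertible. Their composite is invertible too, which is the claim.

By Lemma \ref{two}, the claim applies to $Z=V(f)$. Thus $(V(f),W)$ is universally
excisive for all $f$ and $W$. By symmetry, the claim now applies to every $Z$.
\end{proof}

\begin{cor}\label{blowup}
Let $\pi:Y'\to Y$ be the blow-up of a coherent ideal with zero set $Z$. Then
$E(Y,Z)\to E(Y',\pi^{-1}Z)$ is invertible.
\end{cor}

\begin{proof}
We may assume that $Y$ is affine, and that the ideal is generated by $f_1,\dots,f_r$.
Then $Y'$ is closed in $Y\times\PP^{r-1}$, and, as sets, $B=Y'\cup P$ and
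$Y'\cap P=\pi^{-1}Z$. Our map is the composite of \eqref{elem} and of the map
$E(B,P)\to E(Y',\pi^{-1}Z)$, which is invertible by Proposition \ref{closed}.
\end{proof}

\begin{paragr}
An \emph{abstract blow-up} with centre a closed subset $Z\subset Y$ is a proper morphism
$\pi:Y'\to Y$ inducing an isomorphism of reduced schemes over $Y-Z$. A presheaf $E$ has
\emph{descent by blow-ups} if $E(Y,Z)\to E(Y',\pi^{-1}Z)$ is invertible for all such
data. Together with Nisnevich descent, this amounts to cdh descent \cite{Voe}.
\end{paragr}

\begin{thm}\label{crit}
Every nil-invariant theory has descent by blow-ups.
\end{thm}

\begin{proof}
We may assume that $Y$ and $Y'$ are reduced. Let $U=Y-Z$. By
\cite[Premi\`ere partie, 5.7.12]{RG}, applied to the closure of $U$ in $Y'$, there is an
ideal $I$ with $V(I)\subset Z$ such that $Y''=\Bl_IY\to Y$ factors through $Y'$.
Multiplying $I$ by the ideal of $Z$, we may assume that $V(I)=Z$.

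The universal property of blow-ups gives $Y$-morphisms in both directions between $Y''$
and $\Bl_{I\mathcal{O}_{Y'}}Y'$. They are mutually inverse, because both schemes are
separated over $Y$ and contain $U$ as a schematically dense open subscheme. Let $Z'$ and
$Z''$ be the inverse images of $Z$. In the sequence
$$E(Y,Z)\To E(Y',Z')\To E(Y'',Z'')\, ,$$
the second map and the composite are invertible by Corollary \ref{blowup}. Hence so is
the first.
\end{proof}

\begin{rem}
Localizing invariants are theories (see \ref{locinv}), and $\KH$ is nil-invariant
\cite{Wei,LT}. We recover in this way the descent theorem of \cite{Cis}.
\end{rem}

\begin{paragr}
Suppose now that $S$ is of finite type over a field $k$, and let $G$ be a presheaf of
spectra on $S$-schemes of finite type. Let $V$ be a valuation ring over $S$ whose fraction
field is finitely generated over $k$. The map $\Spec V\to S$ factors through an affine open
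subscheme $\Spec R$. A \emph{model} of $V$ is a finitely generated $R$-subalgebra
$A\subset V$ with the same fraction field as $V$. We put $G(V)=\varinjlim_A G(\Spec A)$.

For $m\in\ZZ\cup\{-\infty\}$, a spectrum is \emph{$m$-truncated} if its homotopy groups
vanish in degrees $>m$. These spectra are stable under limits, extensions and filtered
colimits. The following statement is a form of the familiar fact that valuation rings are
the points of the topology generated by blow-ups; compare \cite{KM}.
\end{paragr}

\begin{prop}\label{val}
Assume that $G$ satisfies condition \textup{(a)} of \ref{deftheory} and has descent by
blow-ups. If $G(V)$ is $m$-truncated for every $V$ as above of transcendence degree
$\leq d$ over $k$, then $G(Y)$ is $m$-truncated for every $S$-scheme $Y$ of finite type and
of dimension $\leq d$.
\end{prop}

\begin{proof}
We argue by induction on $\dim Y$. We may assume that $Y$ is affine and lies over an affine
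open subscheme of $S$. The disjoint union of the reduced irreducible components of $Y$ is an
abstract blow-up whose centre, and the inverse image of whose centre, have smaller
dimension. So we may also assume that $Y$ is integral.

Let $Y'\to Y$ run through the proper birational morphisms with integral source. By descent
and induction, the fibre of $G(Y)\to G(Y')$ is $m$-truncated. It is thus enough to show that
$\varinjlim G(Y')$ is $m$-truncated.

Consider the Riemann--Zariski space $\mathfrak{Y}=\varprojlim Y'$. It is a spectral space,
whose points are the valuation rings of $k(Y)$ containing $\mathcal{O}(Y)$, and its Krull
dimension is at most $d$. For a quasi-compact open subset $W$, put
$\mathcal{G}(W)=\varinjlim G(U)$, where the colimit runs over the pairs $(Y',U)$, with $U$
open in $Y'$, such that the inverse image of $U$ contains $W$. The pairs for which this
inverse image is equal to $W$ are cofinal. Hence $\mathcal{G}$ inherits condition (a), and
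defines a sheaf of spectra on $\mathfrak{Y}$. Its stalks are the spectra $G(V)$, and its
spectrum of global sections is $\varinjlim G(Y')$.

A spectral space of Krull dimension $\leq d$ has homotopy dimension $\leq d$
\cite[Theorem 3.12]{CM}. Sheaves on $\mathfrak{Y}$ are therefore hypercomplete
\cite[7.2.1.12]{HTT}, and a sheaf with $m$-truncated stalks has $m$-truncated sections.
\end{proof}

\section{Descent up to Frobenius}

\begin{paragr}
We denote by $\varphi$ the absolute Frobenius. It is a natural endomorphism of animated
$\FF_p$-algebras, extended from polynomial algebras by sifted colimits, and hence of derived
$\FF_p$-schemes.

Let $R$ be an ordinary $\FF_p$-algebra. If $A$ is an animated $R$-algebra, we write
$\varphi^n_*A$ for its restriction of scalars along $\varphi^n_R$, so that
$\varphi^n_A:A\to\varphi^n_*A$ is a morphism of $R$-algebras. A morphism of $R$-algebras
$\pi:A\to B$ is an \emph{isogeny} if there are an integer $n$ and a morphism of $R$-algebras
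$\psi:B\to\varphi_*^nA$, together with homotopies of morphisms of $R$-algebras
$$\psi\circ\pi\simeq\varphi^n_A\qquad\text{and}\qquad
\varphi^n_*(\pi)\circ\psi\simeq\varphi^n_B\, .$$
By naturality of $\varphi$, isogenies are stable under composition. The next lemma refines
the fact that Frobenius kills higher homotopy groups \cite[\S 11]{BS}.
\end{paragr}

\begin{lemma}\label{isog}
Let $A$ be an animated $R$-algebra with $\Spec A$ bounded. Then $A\to A_\red$ is an isogeny.
\end{lemma}

\begin{proof}
We first observe the following.
\begin{itemize}
\item[$(*)$] If $\delta:C\to M$ is an $R$-linear derivation of an animated $R$-algebra, then
the $R$-linear derivation $\delta\circ\varphi_C:C\to\varphi_*M$ is null-homotopic.
\end{itemize}
It suffices to see that the map $d\varphi:\varphi_C^*L_{C/R}\to L_{C/R}$ is null. Its source
and target, regarded as functors from $R$-algebras to pairs consisting of a ring and a module,
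preserve sifted colimits. Natural transformations between them are thus determined on
polynomial algebras. There the modules are discrete, and $d\varphi=0$.

The map $\pi_0A\to A_\red$ is an isogeny, since a power of Frobenius kills the nilradical. The
map $A\to\pi_0A$ is a finite composite of square-zero extensions \cite[2.2.1.1]{TV}. It remains
to treat a square-zero extension $\pi:A\to B$ by a connective module $M$, classified by a
derivation $\delta:B\to M[1]$. The lifts to $\varphi^n_*A$ of a morphism
$v:C\to\varphi^n_*B$ correspond to the null-homotopies of $\delta\circ v$. Two lifts differ by
a derivation $C\to\varphi^n_*M$, naturally in $C$.

By $(*)$, the morphism $\varphi_B$ has a lift $\psi:B\to\varphi_*A$. Then $\psi\pi$ and
$\varphi_A$ are two lifts of $\varphi_B\pi$, and they differ by a derivation
$\varepsilon:A\to\varphi_*M$. By $(*)$ again, $\varepsilon\circ\varphi_A$ is null, so that
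$\varphi_*(\psi\pi)\circ\varphi_A\simeq\varphi^2_A$. The morphism
$\varphi_*(\psi)\circ\varphi_B$ now shows that $\pi$ is an isogeny, with $n=2$.
\end{proof}

\begin{paragr}\label{setup}
For the rest of the paper, $S$ is a scheme of finite type over a field $k$ of characteristic
$p>0$, and $\Sm_S$ is the category of smooth $S$-schemes of finite type.

A \emph{theory in characteristic $p$} is a presheaf $E$ on all bounded derived
$\FF_p$-schemes, with values in a stable category $\D$, which satisfies conditions (a) and (b)
of \ref{deftheory}. For $Y$ in $\dSch_S$, we let $E_Y$ be the $\D$-valued presheaf on $\Sm_S$
given by
$$E_Y(X)=E(Y\times_SX)\, .$$
The functor $Y\mapsto E_Y$ is a theory over $S$, because the base change of an elementary
square along $X\to S$ is locally an elementary square. The absolute Frobenius of
$Y\times_SX$ defines an endomorphism $\varphi$ of $E_Y$, which is natural in $Y$.

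Let $\D_E$ be the smallest stable full subcategory of $\D$-valued presheaves on $\Sm_S$
containing all the $E_Y$. It is essentially small. For an exact functor $h$ from $\D_E$ to
spectra, we put
$$G_h(Y)=\varinjlim\big(h(E_Y)\overset{\varphi}{\To}h(E_Y)\overset{\varphi}{\To}\cdots\big)\, .$$
This is again a theory over $S$. The colimit is taken after applying $h$, and $h$ need not
commute with filtered colimits. This is where all the uniform bounds below come from.
\end{paragr}

\begin{prop}\label{Gh}
Let $\Spec R$ be an affine open subscheme of $S$, and let $\iota:Y'\to Y$ be a morphism of
affine objects of $\dSch_R$ which corresponds to an isogeny. Then $G_h(Y)\to G_h(Y')$ is
invertible. Moreover, the theory $G_h$ is nil-invariant and has descent by blow-ups.
\end{prop}

\begin{proof}
Write $Y_{[n]}$ for $Y$ with its structural morphism composed with $\varphi^n_S$. By
hypothesis, there is an $S$-morphism $\psi:Y_{[n]}\to Y'$ with
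$\iota\psi\simeq\varphi^n_Y$ and $\psi\iota_{[n]}\simeq\varphi^n_{Y'}$ over $S$. The morphism
$$\theta=1_Y\times\varphi^n_X:Y\times_SX\To Y_{[n]}\times_SX$$
is natural in $X$ and in $Y$. Its composite with $\varphi^n_Y\times1_X$ is the $n$-th power of
the absolute Frobenius of $Y\times_SX$. Hence $(\psi\times1_X)\circ\theta$ induces a morphism
of presheaves $E_{Y'}\to E_Y$ whose composites with $\iota^*$, in either order, are homotopic
to $\varphi^n$. Thus $\iota^*$ is bijective on the homotopy groups of $G_h$.

Nil-invariance is a local question, so it follows from Lemma \ref{isog}. Descent follows from
Theorem \ref{crit}.
\end{proof}

\begin{paragr}\label{temkin}
We shall use the following theorem of Temkin \cite[Theorem 1.3.2]{Tem}. Let $F/k$ be a finitely
generated extension, let $V\supset k$ be a valuation ring of $F$, and let $A_0\subset V$ be a
finitely generated $k$-algebra with fraction field $F$. Then there are a finitely generated
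algebra $A_0\subset A\subset V$ and a finite purely inseparable extension $L/F$ with the
following property: the unique extension of $V$ to $L$ is centred at a regular point of the
normalization of $\Spec A$ in $L$.

We denote by $\mathcal{R}_S$ the class of regular affine $S$-schemes of finite type and of
dimension at most $\dim S$.
\end{paragr}

\begin{prop}\label{trunc}
Let $m\in\ZZ\cup\{-\infty\}$. If $h(E_Y)$ is $m$-truncated for every $Y$ in $\mathcal{R}_S$, then
$G_h(S)$ is $m$-truncated.
\end{prop}

\begin{proof}
By Propositions \ref{Gh} and \ref{val}, it suffices to show that $G_h(V)$ is $m$-truncated when
$V$ has transcendence degree at most $\dim S$. Let $A_0$ be a model of $V$, take $A$ and $L$ as
in \ref{temkin}, and let $B$ be the normalization of $A$ in $L$. The normalization of $A$ in its
own fraction field is again a model of $V$, so we may assume that $A$ is normal. Then
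$B^{p^n}\subset A$ for some $n$, and $\Spec B\to\Spec A$ is a finite homeomorphism. The regular
locus of $B$ is open. After inverting an element of $A$ which is a unit in $V$, we may therefore
assume that $B$ is regular.

The inclusion $A\subset B$ is an isogeny, with $\psi(b)=b^{p^n}$. Hence
$G_h(\Spec A)\simeq G_h(\Spec B)$, and this spectrum is $m$-truncated because $\Spec B$ belongs
to $\mathcal{R}_S$. The models $A$ obtained in this way are cofinal, so $G_h(V)$ is
$m$-truncated.
\end{proof}

\begin{thm}\label{main}
There is an integer $N$, depending only on $S$, with the following property. Let $E$ be a theory
in characteristic $p$, and let $\T_E$ be the smallest stable full subcategory of $\D_E$
containing the presheaves $E_Y$ for $Y$ in $\mathcal{R}_S$. Then the morphism
$$\varphi^N:E_S\To E_S$$
factors through an object of $\T_E$.
\end{thm}

\begin{proof}
First fix $E$. Let $q:\D_E\to\D_E/\T_E$ be the Verdier quotient, and let $h(M)$ be the mapping
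spectrum from $q(E_S)$ to $q(M)$. Then $h(E_Y)=0$ for $Y$ in $\mathcal{R}_S$. Proposition
\ref{trunc}, with $m=-\infty$, gives $G_h(S)=0$. In particular, the class of the identity in
$\pi_0h(E_S)$ is killed by some power $\varphi^N$. This means that $q(\varphi^N)=0$. A morphism
which becomes zero in a Verdier quotient factors through an object of the subcategory
\cite[Lemma 2.1.26]{Nee}. We have thus found an integer which works for $E$.

Suppose that no integer works for all theories. For each $N$, choose a theory $E^{(N)}$, with
values in a stable category $\D^{(N)}$, for which $N$ fails. The family $(E^{(N)})_N$ is a theory
with values in $\prod_N\D^{(N)}$, so some integer $N_0$ works for it. Projecting to the factor of
index $N_0$ gives a contradiction.
\end{proof}

\begin{cor}\label{vanish}
If a theory $E$ in characteristic $p$ vanishes on regular $k$-schemes of finite type, then the
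endomorphism $\varphi^N$ of the presheaf $E_S$ is null-homotopic.
\end{cor}

\begin{proof}
If $Y$ is regular and $X$ is smooth over $S$, then $Y\times_SX$ is regular. Hence $\T_E=0$.
\end{proof}

\section{Representability of $K$-theory up to Frobenius}

\begin{paragr}\label{locinv}
By a \emph{localizing invariant}, we mean a functor $E$ from small idempotent complete
$\FF_p$-linear stable categories to a stable category which sends exact sequences to fibre
sequences. We impose no condition on filtered colimits. We write $E(Y)$ for
$E(\mathit{Perf}(Y))$.

This presheaf is a theory in characteristic $p$. Condition (a) is Thomason's localization
theorem \cite{TT}; see \cite[Appendix A]{LT} for the derived setting. Condition (b) is descent
for derived blow-ups. It is \cite[Theorem 3.7]{KST} for $K$-theory, and it holds for every
additive invariant by the semi-orthogonal decompositions of \cite{Khan}. Evaluating Theorem
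\ref{main} at the object $S$ of $\Sm_S$, we obtain the following statement.
\end{paragr}

\begin{thm}\label{motives}
There is an integer $N$ such that, for every localizing invariant $E$, the morphism
$\varphi^N:E(S)\to E(S)$ factors through a finite iterated extension of shifts of objects
$E(Y)$, where the $Y$ are regular affine $k$-schemes of finite type and of dimension at most
$\dim S$.

\noindent This applies in particular to the noncommutative motive of $S$, that is, to its image
under the universal localizing invariant of \cite{BGT}.
\end{thm}

\begin{paragr}
Let $K$ denote nonconnective $K$-theory. The presheaf $\KH_S$ on $\Sm_S$ is represented by
$\KGL$ in the stable homotopy category $\SH(S)$ \cite{Cis}. The presheaf $K_S$ is not
representable in general, since it need not be homotopy invariant. The next theorem says that it
is representable up to a power of Frobenius.
\end{paragr}

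\begin{thm}\label{KKH}
Let $c:K_S\to\KH_S$ be the canonical morphism of presheaves of spectra on $\Sm_S$. There are an
integer $N$ and a morphism of presheaves $\sigma:\KH_S\to K_S$ such that
$$\sigma\circ c\simeq\varphi^N\qquad\text{and}\qquad c\circ\sigma\simeq\varphi^N\, .$$
\end{thm}

\begin{proof}
The fibre of $K\to\KH$ is a localizing invariant, and it vanishes on regular schemes \cite{Wei}.
By Corollary \ref{vanish}, some power $\varphi^n$ is null on the fibre of $c$, and hence on its
cofibre. So there are morphisms $s,s':\KH_S\to K_S$ with $sc\simeq\varphi^n$ and
$cs'\simeq\varphi^n$. Put $\sigma=scs'$. Then $\sigma c\simeq s\varphi^nc\simeq\varphi^{2n}$ and
$c\sigma\simeq c\varphi^ns'\simeq\varphi^{2n}$.
\end{proof}

\begin{cor}\label{NK}
Let $R$ be a finitely generated $k$-algebra. There is a power $q$ of $p$ with the following
property. For every smooth $R$-algebra $A$, every $r\geq0$ and every $n\in\ZZ$, the endomorphism of
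$K_n(A[t_1,\dots,t_r])$ induced by
$$\textstyle\sum a_It^I\longmapsto\sum a_I^q\,t^I$$
has its image in $K_n(A)$.
\end{cor}

\begin{proof}
Apply Corollary \ref{vanish}, with $S=\Spec R$, to the theories which send $Y$ to the cofibre of
$K(Y)\to K(Y\times\Aff^r)$. The integer $N$ does not depend on the theory, hence not on $r$.
\end{proof}

\begin{rem}
The exponent cannot be bounded in terms of the dimension. For $R=k[x]/(x^{p^m+1})$, the class of
the unit $1+xt$ in $K_1(R[t])$ shows that one needs $q>p^m$ in Corollary \ref{NK}.
\end{rem}

\begin{cor}\label{fitting}
Assume that $k$ is perfect, and let $N$ be as in Theorem \ref{KKH}. For every $X$ in $\Sm_S$ and
every $n>\dim X$, we have
$$K_n(X)=\ker(\varphi^N)\oplus\operatorname{im}(\varphi^N)\, .$$
The first summand is the kernel of $K_n(X)\to\KH_n(X)$. The second maps isomorphically onto
$\KH_n(X)$, and is uniquely $p$-divisible.
\end{cor}

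\begin{proof}
We first recall why $\KH_n(X)$ is uniquely $p$-divisible; see also \cite{KST2}. If $V$ is a
valuation ring of characteristic $p$, then $K(V)\simeq\KH(V)$, the group $K_n(V;\ZZ/p)$ embeds in
$\Omega^n_{V/\FF_p}$, and the module $\Omega^1_{V/\FF_p}$ is flat \cite{KM}. As $k$ is perfect, it
follows that $\KH_n(V;\ZZ/p)=0$ when $n$ exceeds the transcendence degree of $V$ over $k$. By
Proposition \ref{val}, the spectrum $\KH(X)/p$ is $(\dim X)$-truncated, which gives the assertion.

Next, $\KH[1/p]$ is invariant under universal homeomorphisms, by \cite{EK} and the representability
theorem. So $\varphi$ is bijective on $\KH_n(X)$ for $n>\dim X$. On these groups, $c\sigma$ is then
bijective, whence $K_n(X)=\ker(c)\oplus\operatorname{im}(\sigma)$, with $c$ surjective and $\sigma$
injective. Since $\sigma c=\varphi^N$, we have $\ker(c)=\ker(\varphi^N)$ and
$\operatorname{im}(\sigma)=\operatorname{im}(\varphi^N)$.
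\end{proof}

\begin{paragr}\label{syn}
When the action of Frobenius is known, we obtain statements in which it no longer appears. Let
$\ZZ_p(j)$, for $j\geq0$, be the syntomic complexes of derived $\FF_p$-schemes. They are
$p$-complete Zariski sheaves with the following properties; see \cite[\S 8]{BMS} and
\cite[\S 4]{EM}.
\begin{itemize}
\item[(i)] The sheaf $\ZZ_p(j)/p$ has a natural finite filtration whose graded pieces are shifts of
the sheaves $\mathbf{R}\Gamma(-,\Lambda^aL_{-/\FF_p})$.
\item[(ii)] Frobenius acts on $H^i(Y,\ZZ_p(j))$ as multiplication by $p^j$.
\item[(iii)] If $Y$ is regular, then $H^i(Y,\ZZ_p(j))=0$ for $i<j$.
\end{itemize}
\end{paragr}

\begin{prop}
There is an integer $N$ such that, for every $X$ in $\Sm_S$ and all $i<j$, the group
$H^i(X,\ZZ_p(j))$ is killed by $p^{Nj}$.
\end{prop}

\begin{proof}
Let us check that $\ZZ_p(j)$ is a theory. By (i), it suffices to verify condition (b) for
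$\mathbf{R}\Gamma(-,\Lambda^aL_{-/\FF_p})$. Let $Y$ be affine, with a morphism to
$\Aff^r=\Aff^r_{\FF_p}$, and let $W$ be one of the four terms of the reduction of \eqref{univ}
modulo $p$. The transitivity triangle for the projection $Y\times_{\Aff^r}W\to W$ gives a finite
filtration on the value of our functor at $Y\times_{\Aff^r}W$. It is natural in $W$, and its graded
pieces are
$$\mathbf{R}\Gamma(W,\Omega^b_W)\otimes^{\mathbf{L}}_{\mathcal{O}(\Aff^r)}\Lambda^{a-b}L_{Y/\Aff^r}\, .$$
The functor $\mathbf{R}\Gamma(-,\Omega^b)$ sends the blow-up square of the origin of $\Aff^r$ to a
cartesian square \cite[IV.1]{Gros}. This proves (b).

Let $E$ be the family of all the $\ZZ_p(j)$, a theory with values in sequences of spectra. For a
presheaf $M=(M_j)_{j\geq0}$ on $\Sm_S$, put
$$h(M)=\prod_{(X,i,j,\alpha)}M_j(X)[i]\, ,$$
where $X$ runs through a skeleton of $\Sm_S$, $i<j$, and $\alpha\in H^i(X,\ZZ_p(j))$. By (iii), the
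spectrum $h(E_Y)$ is $(-1)$-truncated for $Y$ in $\mathcal{R}_S$. By Proposition \ref{trunc}, we have
$\pi_0G_h(S)=0$. The element of $\pi_0h(E_S)$ whose component of index $(X,i,j,\alpha)$ is $\alpha$
is therefore killed by some $\varphi^N$. By (ii), we get $p^{Nj}\alpha=0$ for every $\alpha$.
\end{proof}

Our last application concerns Bass' conjecture that the $K$-groups of regular schemes of finite type
over $\ZZ$ are finitely generated. This is false for singular schemes, as
$K_1(\FF_p[x,t]/(x^2))$ shows. Over a finite field, the regular case nevertheless implies a
finiteness statement for arbitrary singularities.

\begin{thm}
Let $k$ be a finite field. Assume that the $K$-groups of smooth affine $k$-schemes of dimension
$\leq d$ are finitely generated. Then, for every $k$-scheme $S$ of finite type and of dimension
$\leq d$, there is an integer $N$ such that the groups
$$\varphi^NK_n(S)\qquad\text{and}\qquad\varphi^N\KH_n(S)$$
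are finitely generated for all $n\in\ZZ$.
\end{thm}

\begin{proof}
Regular $k$-schemes of finite type are smooth, and $K$ and $\KH$ agree on them. The spectra with
finitely generated homotopy groups are stable under shifts and extensions. By Theorem
\ref{motives}, the endomorphisms $\varphi^N$ of $K(S)$ and of $\KH(S)$ factor through such spectra.
\end{proof}

\end{document}
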